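\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\PP}{\mathbb{P}}
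\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title{Existence of stable sheaves on del Pezzo surfaces via acyclic quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dr\'ezet and Le Potier showed that exceptional bundles decide which Chern characters on $\PP^2$ contain stable sheaves. We prove the same on every anticanonically polarized del Pezzo surface, including those of degree $1$ and $2$. For an arbitrary polarization we show that the only further obstructions come from exceptional collections which generate the derived category of an acyclic quiver. We also prove a conjecture of Coskun and Huizenga on generic Harder--Narasimhan filtrations on Hirzebruch surfaces $\FF_e$, allowing exceptional collections of complexes when $e\geq2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exceptional bundles and the existence problem}

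The most basic question about a moduli space of sheaves on a surface is whether it has any points. Bogomolov's inequality $\Delta\geq0$ is necessary and a large discriminant $\Delta$ is sufficient, but the range in between is understood on few surfaces. The model answer was found on $\PP^2$ by Dr\'ezet and Le Potier \cite{DLP85}. If $V$ is semistable and $E$ is an exceptional bundle of slightly larger slope, then $\Hom(E,V)=\Ext^2(E,V)=0$, so that $\chi(E,V)\leq0$. They proved that for $\Delta>1/2$ these inequalities are the only restrictions.

Rudakov extended this to $\PP^1\times\PP^1$ \cite{Rud94}. On any del Pezzo surface polarized by $-K$, he reduced the problem to the existence of certain complete families, which he constructed on $\FF_1$ \cite{Rud96}. Levine and Zhang then constructed them in degree at least $3$ \cite{LeZ24}, leaving degrees $1$ and $2$ open. In these degrees the inequality $H\cdot(K+F)<0$, where $F$ is a conic, fails for $H=-K$. This is the inequality that places the semistable sheaves in an irreducible stack of prioritary sheaves.

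Other polarizations were studied by Coskun and Huizenga on Hirzebruch surfaces \cite{CH21}. They showed that the Harder--Narasimhan factors of a general prioritary sheaf have close slopes and are orthogonal for the Euler form, and they turned this into an algorithm. They also discovered that exceptional bundles no longer suffice: there can be two factors, neither of them semiexceptional, built from orthogonal Kronecker modules. They conjectured that such a pair of factors always comes from a full exceptional collection \cite[Conjecture 1.16]{CH21}.

Our goal is to solve the existence problem on all del Pezzo surfaces and for all polarizations, by showing that orthogonal factors always come from exceptional collections. This is an analogue for surfaces of the theorem of Derksen and Weyman that a Schur sequence of a quiver is refined by an exceptional sequence \cite{DW11}. The main step is to prove that a moduli space on which a theta function has no zeros consists of representations of an acyclic quiver without relations. The closest earlier statements are the descriptions of special moduli spaces by Kronecker modules due to Dr\'ezet \cite{Dre87} and Karpov \cite{Kar94}, where the exceptional collection is part of the data. Here it has to be produced.

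\subsection{Outline of the paper}

Let $X$ be a del Pezzo surface and $H$ a polarization. We write $\mu_H$ for the slope and $\mu_0$ for the slope with respect to $-K$. In \S\ref{S:prel} we recall the tools we need. We also refine Gieseker stability by breaking ties between non-proportional classes. The resulting order is denoted by $p_H$, and \emph{$H$-semistable} refers to it. A class contains a Gieseker-semistable sheaf if and only if it is a sum of $H$-semistable classes with the same reduced Hilbert polynomial, so nothing is lost.

In \S\ref{S:orth} we show that a class containing a sheaf with close Harder--Narasimhan slopes is a sum of orthogonal semistable classes. The core of the paper is \S\ref{S:quiv}. The objects orthogonal to a stable sheaf with $\Delta\geq1/2$ turn out to form a hereditary category of Bridgeland-semistable objects. Along a complete curve in this category the Jordan--H\"older factors cannot move, and this forces them to be exceptional. The outcome is:

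\begin{theorem}\label{T:refine}
Let $V_1,\dots,V_\ell$ be $H$-semistable sheaves with $p_H(V_1)>\dots>p_H(V_\ell)$, $\mu_H(V_1)-\mu_H(V_\ell)<-K\cdot H$ and $\chi(V_i,V_j)=0$ for $i<j$. Then there is a full exceptional collection, divided into consecutive blocks $(\fE_\ell,\dots,\fE_1)$, such that $V_i\in\langle\fE_i\rangle$ for all $i$.
\end{theorem}

In \S\ref{S:hirz} we deduce the conjecture of Coskun and Huizenga (Corollary \ref{C:CH}). On $\FF_0$ and $\FF_1$ the collection we find consists of vector bundles. On $\FF_e$ with $e\geq2$ it consists of objects of the derived category, and we do not prove that they can be chosen to be sheaves.

The existence problem is treated in \S\ref{S:dP}. For the anticanonical polarization we obtain, in every degree:

\begin{theorem}\label{T:anti}
A class $v$ with positive rank and $\Delta(v)\geq1/2$ is $(-K)$-semistable if and only if
\begin{equation}\label{E:DL}
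\chi(E,v)\leq0\quad\text{for every exceptional bundle $E$ with }0\leq\mu_0(E)-\mu_0(v)<K^2.
\end{equation}
If $\Delta(v)>1/2$, this is also equivalent to the existence of a $\mu_0$-stable sheaf of class $v$, and to that of a Gieseker-stable one.
\end{theorem}

The $(-K)$-semistable classes with $\Delta<1/2$ are the positive multiples of the classes of exceptional bundles. For other polarizations, the single bundle $E$ must be replaced by an exceptional collection whose extension closure is the category of representations of an acyclic quiver. This leads to the notion of an \emph{obstructed} class (Definition \ref{D:obs}), which only involves sheaves of smaller rank.

\begin{theorem}\label{T:any}
A class of positive rank is $H$-semistable if and only if it is $(-K)$-semistable and it is not obstructed at any polarization on the segment from $-K$ to $H$.
\end{theorem}

Along the way we prove that a class is $H$-semistable as soon as one of its positive multiples is (Proposition \ref{P:sat}).

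\section{Preliminaries}\label{S:prel}

This section fixes notation and states the results we quote. Except in \S\ref{S:hirz}, $X$ is a complex del Pezzo surface with canonical class $K$ and degree $d=K^2$. A polarization is an ample $\QQ$-divisor. For $A,B\in D^b(X)$ we write $\Hom^n(A,B):=\Hom(A,B[n])$, and $A\perp B$ when all these spaces vanish. By Serre duality, $A\perp B$ if and only if $B\perp A\otimes K$.

\subsection{Numerical invariants}

For $v\in K_0(X)$ let $r(v)$ be the rank and $\deg v:=-K\cdot c_1(v)$. If $r(v)>0$, set $\nu:=c_1/r$, $\Delta:=\nu^2/2-\ch_2/r$, $\mu_H:=H\cdot\nu$ and $\mu_0:=-K\cdot\nu$. We put $\kappa_H:=-K\cdot H$. With $P(D):=1+D\cdot(D-K)/2$, Riemann--Roch gives
\begin{align}
\chi(v,w)&=r(v)r(w)\big(P(\nu(w)-\nu(v))-\Delta(v)-\Delta(w)\big),\label{E:RR}\\
\chi(v,w)-\chi(w,v)&=r(v)\deg w-r(w)\deg v,\label{E:skew}
\end{align}
the second formula holding in all ranks. In particular $\chi(v,v)=r(v)^2(1-2\Delta(v))$.

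Let $x(D)$ be the orthogonal projection of a divisor $D$ to $K^\perp$, on which $|x|^2:=-x^2$ is positive definite. If $D$ has degree $-s$, then
\begin{equation}\label{E:P}
D^2=\frac{s^2}{d}-|x(D)|^2,\qquad P(D)=1-\frac{s(d-s)}{2d}-\frac{|x(D)|^2}{2}.
\end{equation}

\subsection{Semistable sheaves}\label{S:ss}

Fix a basis $D_1,\dots,D_\rho$ of $\Pic X$ and order the vectors
\[
p_H(v):=\big(\mu_H(v),\ \chi(v)/r(v),\ D_1\cdot\nu(v),\dots,D_\rho\cdot\nu(v)\big)
\]
lexicographically. Two of them are equal only when the classes are proportional. A torsion-free sheaf $V$ is \emph{$H$-(semi)stable} if $p_H(V')<p_H(V)$ (resp.\ $\leq$) for all nonzero proper subsheaves $V'$. Vector-valued slopes of this kind are used in \cite{KO95}. A class is \emph{$H$-semistable} if it contains such a sheaf. We use the following standard facts \cite{HL10,MW97}.

\begin{enumerate}
\item Harder--Narasimhan (HN) and Jordan--H\"older filtrations exist. The classes of the stable factors and of the direct summands of a semistable sheaf are proportional to its class.
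\item In a fixed class, $H$-semistability is Gieseker semistability twisted by $\sum\epsilon^iD_i$ for small $\epsilon>0$. So it is an open condition, and the moduli space is a projective GIT quotient. In particular, a family of semistable sheaves over the generic point of a smooth projective curve extends over the whole curve after a finite base change.
\item If $v=\sum v_i$ with $r(v_i)>0$, then
\[
r(v)\Delta(v)=\sum r(v_i)\Delta(v_i)-\tfrac12\sum r(v_i)\big(\nu(v_i)-\nu(v)\big)^2.
\]
By Bogomolov's inequality and the Hodge index theorem, $v$ has only finitely many decompositions into $\mu_H$-semistable classes with slopes in a given bounded interval. This remains true if $H$ is allowed to vary in a compact segment.
\item On a compact segment of polarizations, the semistability and the slope-semistability of sheaves of class $v$ change only at finitely many rational points, the \emph{walls}. A sheaf which is semistable on an open interval is slope-semistable at its endpoints.
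\end{enumerate}

\begin{lemma}\label{L:basic}
Let $V,W$ be $H$-semistable.
\begin{enumerate}
\item[(a)] If $\mu_H(V)-\mu_H(W)<\kappa_H$, then $\Ext^2(V,W)=0$. If also $p_H(V)>p_H(W)$, then $\chi(V,W)\leq0$, with equality if and only if $V\perp W$.
\item[(b)] If $\Delta(V)<1/2$, then $V\simeq E^{\oplus n}$ for an $H$-stable exceptional bundle $E$, determined by the class of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from stability and Serre duality. In (b), any two stable sheaves $E,E'$ with classes proportional to $[V]$ have $\chi(E,E')>0$ and $\Ext^2(E,E')=0$. Hence they are isomorphic and exceptional. Torsion-free exceptional sheaves are locally free \cite{KO95}.
\end{proof}

By (a), the stack of $H$-semistable sheaves of a given class is smooth. We call its connected components \emph{$H$-components}. They are irreducible, and we shall not need to know how many there are.

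\subsection{Exceptional collections and quivers}\label{S:exc}

By Kuleshov and Orlov \cite{KO95}, an exceptional object of $D^b(X)$ is a shift of a $\mu_0$-stable bundle or of a line bundle on a $(-1)$-curve. Moreover, every exceptional collection is part of a full one, and any two full ones are related by mutations and shifts.

\begin{definition}
An exceptional collection $\fS=(S_1,\dots,S_k)$ in $D^b(X)$ is a \emph{quiver collection} if $\Hom^n(S_i,S_j)=0$ for $i\neq j$ and $n\neq1$. Its extension closure is denoted by $\cK_\fS$.
\end{definition}

The derived endomorphism algebra of $\bigoplus S_i$ is formal for degree reasons. So $\langle\fS\rangle\simeq D^b(Q)$, where $Q$ is the acyclic quiver with $\dim\Hom^1(S_i,S_j)$ arrows from $i$ to $j$, and $\cK_\fS$ is the category of representations of $Q$. Families of objects of $\cK_\fS$ correspond to families of representations. For full collections see \cite[\S2.6--2.7]{Mai17}; the general case is the same, because lying in $\langle\fS\rangle$ is an open condition. In particular, an $H$-component contained in $\cK_\fS$ is an open substack of the irreducible stack of representations of some dimension vector.

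We need two facts about representations of $Q$.
\begin{enumerate}
\item[(Q1)] \cite{Sch91,Kin94} Fix a representation $R$ and a dimension vector $\alpha$ with $\chi(\alpha,R)=0$. The representations $A$ of dimension $\alpha$ with $A\perp R$ are those where a certain semi-invariant of weight $\theta=\chi(\cdot,R)$ does not vanish. So they are $\theta$-semistable, and they map to an affine open subset of King's moduli space.
\item[(Q2)] \cite[Theorem 3.3]{Sch92} If $\Ext^1(A,B)=0$, then every representation of dimension $\underline{\dim}\,A+\underline{\dim}\,B$ has a subrepresentation of dimension $\underline{\dim}\,A$.
\end{enumerate}

\subsection{Bridgeland stability}\label{S:brid}

The \emph{slopes} of a sheaf are the $\mu_0$-slopes of its HN factors, with torsion counted as $+\infty$. For $b\in\QQ$, let $\cA_b\subset D^b(X)$ be the heart generated by the sheaves $T$ with slopes $>b$ and the shifts $F[1]$ of the sheaves $F$ with slopes $\leq b$.

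\begin{enumerate}
\item[(B1)] \cite[Theorem 5.10]{Del25}, extending \cite{FLZ22}. Let $Z$ have imaginary part $\deg-b\,r$, and real part $-\ch_2$ plus a linear function of $(r,c_1)$. Suppose that for some $\epsilon>0$ we have $\Re Z(F)\geq\epsilon\, r(F)$ for all $\mu_0$-semistable $F$ with $|\mu_0(F)-b|<\epsilon$. Then $\sigma=(\cA_b,Z)$ is a geometric stability condition.
\item[(B2)] For such $\sigma$, the $\sigma$-semistable objects of fixed class and phase form an open substack of finite type of the stack of complexes. It has a good moduli space, whose points are the S-equivalence classes \cite[\S7]{AHH23}. (The openness and boundedness hypotheses hold by \cite{Tod08,PT19}, as the space of geometric stability conditions is connected \cite{Del25}.)
\item[(B3)] \cite[Theorem 1.1]{BM14} Let $\mathcal E$ be a family of $\sigma$-semistable objects of phase $1/2$ over a smooth projective curve. If $\Re Z(Rp_{X*}\mathcal E)=0$, then two general members are S-equivalent.
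\item[(B4)] \cite[Theorems 1.2 and 4.12]{AHR20} At a polystable object $S$ with $\Hom^2(S,S)=0$ the stack is smooth, and the good moduli space is \'etale locally isomorphic to $\Hom^1(S,S)/\!/\Aut(S)$. The same holds for King's moduli spaces.
\end{enumerate}

\section{Orthogonal decompositions}\label{S:orth}

In this section we attach to a class an orthogonal decomposition, which plays the role of the generic HN filtration of \cite{DLP85,CH21}. It is found by minimizing, so that no irreducible ambient family is needed.

\subsection{General stable sheaves}

Consider a nonempty open substack of the stack of torsion-free sheaves of class $v$ on which $\Ext^2(V,V)=0$. Suppose that every member has a filtration with torsion-free factors $\gr_1,\dots,\gr_\ell$, where $\gr_1$ is the subsheaf, such that $\Ext^2(\gr_j,\gr_i)=0$ for $i\leq j$. At these points the stack of filtered sheaves is smooth of dimension $-\sum_{i\leq j}\chi(\gr_j,\gr_i)$ \cite[\S2.A]{HL10}. One of its countably many components must dominate a component of our stack, which has dimension $-\chi(v,v)$. Thus, for one of these filtrations,
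\begin{equation}\label{E:dim}
\sum_{i<j}\chi(\gr_i,\gr_j)\geq0.
\end{equation}

\begin{lemma}\label{L:gen}
\begin{enumerate}
\item[(a)] A simple torsion-free sheaf $V$ has $\Ext^2(V,V)=0$, and a general deformation of $V$ is $\mu_0$-stable.
\item[(b)] If $v$ is $H$-semistable, there is a sheaf which is both $H$-stable and $\mu_0$-stable, with class proportional to $v$. If $\Delta(v)>1/2$, it can be taken of class $v$.
\end{enumerate}
\end{lemma}

A sheaf as in (b) is stable for every polarization on the segment from $-K$ to $H$. For $\FF_0$ and $\FF_1$ compare \cite{CH21}.

\begin{proof}
(a) A nonzero map $V\to V\otimes K$, multiplied by a section of $-K$, would give a nonzero endomorphism vanishing on a curve. So $\Ext^2(V,V)=0$.

Suppose that no simple deformation of $V$ is $\mu_0$-stable. Each of them has a filtration with $\ell\geq2$ $\mu_0$-stable factors of non-increasing slopes, and we may assume that $V$ has one satisfying \eqref{E:dim}. Let $C$ be the complex of derived endomorphisms of $V$ which map each step into the previous one. It is an iterated extension of the complexes $R\Hom(\gr_j,\gr_i)$ with $i<j$, so $\chi(C)\geq0$ by \eqref{E:dim} and \eqref{E:skew}. We have $H^2(C)=0$ by the slopes, and $H^0(C)=0$ because $V$ is simple. Hence $H^1(C)=0$. But then every element of $\bigoplus\End(\gr_i)$ lifts to an endomorphism of $V$, a contradiction.

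(b) Apply (a) to a stable factor. If $\Delta(v)>1/2$, any two positive multiples $v',v''$ of $v$ have $\chi(v',v'')<0$. So \eqref{E:dim} shows that some semistable sheaf of class $v$ is stable.
\end{proof}

\begin{lemma}\label{L:ineq}
Let $U$ be $\mu_0$-stable with $\Delta(U)\geq1/2$, and let $G$ be $\mu_0$-semistable with $0\leq\mu_0(G)-\mu_0(U)<d$. Then $\chi(G,U)\leq0$.
\end{lemma}

\begin{proof}
We may assume that $G$ is $\mu_0$-stable. As $\Ext^2(G,U)=0$, we may also assume that there is a nonzero map $G\to U$. It is then injective with cokernel of finite length, and $\chi(G,U)\leq\chi(U,U)\leq0$.
\end{proof}

\subsection{Minimal decompositions}

\begin{lemma}\label{L:min}
Let $J$ be an interval for the lexicographic order, with bounded first coordinate. Suppose that $v$ is a sum of $H$-semistable classes whose vectors $p_H$ lie in $J$. Then among the decompositions of this kind there is one, $v=v_1+\dots+v_\ell$, which minimizes $\sum r(v_i)\mu_H(v_i)^2$ and satisfies
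\[
p_H(v_1)>\dots>p_H(v_\ell),\qquad\Ext^1(V_i,V_j)=0\quad(i<j)
\]
for all $H$-semistable sheaves $V_i$ of class $v_i$. In particular $\chi(v_i,v_j)\geq0$ for $i<j$.
\end{lemma}

\begin{proof}
There are finitely many such decompositions. Let $q(u)$ be the scalar product of $p_H(u)$ with $(1,\epsilon,\epsilon^2,\dots)$. For small $\epsilon>0$, the function $q$ orders the summands that occur in the same way as $p_H$, and a decomposition minimizing $\sum r(v_i)q(v_i)^2$ also minimizes $\sum r(v_i)\mu_H(v_i)^2$. Take such a decomposition, and merge the summands with equal $p_H$.

Let $0\to V_j\to W\to V_i\to0$ be an extension with $i<j$. The values of $q$ on the HN factors of $W$ lie between $q(v_j)$ and $q(v_i)$. Since $r\cdot q$ is additive, replacing $v_i,v_j$ by these factors strictly decreases the sum, unless the factors have classes $v_i$ and $v_j$. So $W$ has a semistable subsheaf of class $v_i$. This subsheaf meets $V_j$ trivially, since otherwise its $p_H$ would be less than $p_H(v_i)$. Hence it maps isomorphically to $V_i$, and the extension splits.
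\end{proof}

\begin{definition}
An \emph{orthogonal decomposition} of $v$ at $H$, of \emph{length} $\ell$, is an expression $v=v_1+\dots+v_\ell$ with $H$-semistable summands such that
\[
p_H(v_1)>\dots>p_H(v_\ell),\qquad\mu_H(v_1)-\mu_H(v_\ell)<\kappa_H,\qquad\chi(v_i,v_j)=0\quad(i<j).
\]
A torsion-free sheaf is \emph{narrow} at $H$ if the $\mu_H$-slopes of its HN factors differ by less than $\kappa_H$. A class is \emph{narrow} if it contains such a sheaf.
\end{definition}

Being narrow is an open condition on $H$. By Lemmas \ref{L:min} and \ref{L:basic}, a narrow class has an orthogonal decomposition.

\begin{lemma}\label{L:cross}
Suppose that $v$ contains a $\mu_{H'}$-semistable sheaf. Then either $v$ is $H$-semistable, or it has an orthogonal decomposition of length at least $2$ at some polarization on the segment from $H'$ to $H$.
\end{lemma}

\begin{proof}
Consider the last point of the segment at which $v$ contains a slope-semistable sheaf. If this point is $H$, then $v$ is narrow at $H$. Otherwise $v$ is narrow, but not semistable, slightly beyond it.
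\end{proof}

\section{Orthogonal sheaves and quiver representations}\label{S:quiv}

In this section we prove Theorem \ref{T:refine}. We then show that an orthogonal decomposition of length at least $2$ excludes semistable sheaves.

\subsection{The objects orthogonal to a stable sheaf}

Let $U$ be a $\mu_0$-stable sheaf with $\Delta(U)\geq1/2$, and put $m:=\mu_0(U)$. Choose a rational number $b$ between $m+d/3$ and $m+2d/3$ with $2b\notin\ZZ$, and set
\[
Z:=-\frac{\chi(\cdot,U)}{r(U)}+i(\deg-b\,r),\qquad\cW:=\{A\in\cA_b\mid A\perp U\}.
\]

\begin{proposition}\label{P:perp}
The pair $\sigma=(\cA_b,Z)$ is a stability condition, and the following hold.
\begin{enumerate}
\item[(a)] The nonzero objects of $\cW$ are $\sigma$-semistable of phase $1/2$, and their stable factors lie in $\cW$.
\item[(b)] $\Hom^n(A',A)=0$ for all $A,A'\in\cW$ and $n\geq2$.
\item[(c)] A sheaf $V$ with $V\perp U$ is a direct sum $T\oplus F$ with $T\in\cW$ and $F[1]\in\cW$.
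\end{enumerate}
\end{proposition}

Part (b) is in the spirit of the $\Ext^2$ vanishing of Li and Zhao \cite{LiZ19}. Here it is derived from the orthogonality to $U$.

\begin{proof}
Let $F$ be $\mu_0$-stable with slope close to $b$. Then $r(F)\geq3$ because $2b\notin\ZZ$, and $\chi(F,F)\leq1$ gives $\Delta(F)\geq1/2-1/18$. By \eqref{E:RR} and \eqref{E:P},
\[
\frac{\chi(F,U)}{r(F)r(U)}\leq1-\frac d9-\Big(\frac12-\frac1{18}\Big)-\frac12\leq-\frac1{18}.
\]
The bound passes to $\mu_0$-semistable sheaves by additivity, so (B1) applies.

Now let $U'$ be any $\mu_0$-stable sheaf. Let $\mathcal H$ be a tilt of the category of sheaves, generated by sheaves with slopes $>\mu_0(U')$ and by shifts of sheaves with slopes $<\mu_0(U')+d$. By stability and Serre duality, the functor $\Hom^n(\cdot,U')$ vanishes on $\mathcal H$ unless $n\in\{1,2\}$. This has two consequences.
\begin{enumerate}
\item[(i)] If $A\in D^b(X)$ and $A\perp U'$, then $H^j_{\mathcal H}(A)\perp U'$ for all $j$, since the spectral sequence degenerates.
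\item[(ii)] If $B\subset A$ in $\mathcal H$ and $A\perp U'$, then $\Hom^2(B,U')=\Hom^3(A/B,U')=0$. So $\chi(B,U')\leq0$, with equality if and only if $B\perp U'$.
\end{enumerate}
Applying (ii) to $\mathcal H=\cA_b$ and $U'=U$ gives (a).

For (b), let $\cB$ be the heart generated by the sheaves with slopes $\geq m$ and the shifts of the sheaves with slopes $<m$. As $b-d<m<b$, we have $A\in D^{\leq0}_\cB$ and $A'\otimes K\in D^{\geq0}_\cB$. By Serre duality this settles the case $n\geq3$. For $n=2$, suppose that $f\colon A\to A'\otimes K$ is nonzero, and let $I\neq0$ be the image of $H^0_\cB(f)$ in $\cB$.

We have $A'\otimes K\perp U\otimes K$, and (i) and (ii) apply to $\mathcal H=\cB$ and $U'=U\otimes K$. Therefore
\[
\chi(U,I)=\chi(I,U\otimes K)\leq0.
\]

Next we show that $\chi(I,U)\geq0$. Complete $A\to I$ to a triangle $N\to A\to I$. Then $N\in D^{\leq0}_\cB$, so the cohomology sheaves of $N$ lie in degrees $\leq0$, and $H^0(N)$ has slopes $\geq m$. Let $G$ be the HN factor of $H^0(N)$ of slope $m$, possibly zero, and form the triangle $N'\to N\to G$. Since $H^0(N')$ has slopes $>m$, we have $\Hom^n(N',U)=0$ for $n\leq0$. For $n\geq2$ we have
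\[
\Hom^n(N,U)=\Hom^{n+1}(I,U)=0,\qquad\Hom^{n+1}(G,U)=0,
\]
and hence $\Hom^n(N',U)=0$. So $\chi(N',U)\leq0$. Also $\chi(G,U)\leq0$ by Lemma \ref{L:ineq}. Thus $\chi(I,U)=-\chi(N,U)\geq0$.

By \eqref{E:skew}, the two inequalities give $\deg I-m\,r(I)\leq0$. But $H^{-1}(I)$ has slopes $<m$, while $H^0(I)$ is a quotient of $H^0(A)$ and so has slopes $>m$. This forces $I$ to be a sheaf of finite length. Then $\chi(U,I)>0$, a contradiction.

For (c), write $0\to T\to V\to F\to0$ with $T,F[1]\in\cA_b$. Both objects lie in $\cW$ by (i), and $\Ext^1(F,T)=\Hom^2(F[1],T)=0$ by (b).
\end{proof}

\subsection{Components orthogonal to a sheaf}

\begin{lemma}\label{L:const}
Let $\fN$ be a stack of semistable objects as in (B2), or a stack of King-semistable objects of $\cK_\fS$ for a quiver collection $\fS$. Let $N$ be its good moduli space. Let $\fM$ be an $H$-component which, up to shift, is contained in $\fN$. Suppose that every family in $\fM$ over a smooth projective curve maps to a point of $N$, and that the stable factors $S_1,\dots,S_k$ in $\fN$ of some member satisfy $\Hom^n(S_i,S_j)=0$ for $n\geq2$. Then all members have the same stable factors, and these form a quiver collection in a suitable order.
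\end{lemma}

\begin{proof}
Two points of $\fM$ are joined by an irreducible curve, which can be completed by \S\ref{S:ss}(2). So $\fM$ maps to a single point of $N$, represented by a polystable object $S=\bigoplus S_i^{\oplus n_i}$.

The substack $\fM$ is open and irreducible, and its closure contains $S$. Since $\fN$ is smooth at $S$, this closure is a neighbourhood of $S$. Hence $N$ has dimension $0$ at $[S]$, and by (B4) so does $\Hom^1(S,S)/\!/\Aut(S)$.

It follows that the quiver with $\dim\Hom^1(S_i,S_j)$ arrows from $i$ to $j$ has no loops or oriented cycles, because the trace along one would be a nonconstant invariant. The $S_i$ are non-isomorphic simple objects of an abelian category with no higher extensions between them, so the claim follows.
\end{proof}

\begin{theorem}\label{T:quiver}
Let $\fM$ be an $H$-component, and let $U$ be a $\mu_0$-stable sheaf with $\Delta(U)\geq1/2$ such that $V\perp U$ for all $V\in\fM$. Then $\fM\subset\cK_\fS$ for some quiver collection $\fS$.
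\end{theorem}

\begin{proof}
Write $V=T\oplus F$ as in Proposition \ref{P:perp}(c). The classes of $T$ and $F$ are multiples of $[V]$, and their slopes lie on opposite sides of $b$. So one of them is zero, and which one depends only on $[V]$. Thus $\fM$ or $\fM[1]$ is contained in $\cW$.

Let $\mathcal E$ be a family in $\fM$ over a smooth projective curve $C$. The complex $R\mathcal Hom_{p_C}(p_X^*(U\otimes K^{-1}),\mathcal E)$ on $C$ has acyclic fibres, so it is zero. Hence
\[
\chi(Rp_{X*}\mathcal E,U)=\chi(U\otimes K^{-1},Rp_{X*}\mathcal E)=0,
\]
and $C$ is contracted by (B3). We conclude by Lemma \ref{L:const} and Proposition \ref{P:perp}(a),(b).
\end{proof}

\begin{definition}
A quiver collection $\fS$ with $\fM\subset\cK_\fS$ is \emph{minimal} for $\fM$ if every $G\in D^b(X)$ with $V\perp G$ for all $V\in\fM$ satisfies $S\perp G$ for all $S\in\fS$.
\end{definition}

\begin{lemma}\label{L:minimal}
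If $\fM\subset\cK_\fS$, then $\cK_\fS$ contains a quiver collection which is minimal for $\fM$.
\end{lemma}

\begin{proof}
Suppose that $\fS$ is not minimal, as witnessed by $G$. The right adjoint of the inclusion $\langle\fS\rangle\subset D^b(X)$ sends $G$ to a nonzero object of $D^b(Q)$, which is the direct sum of its shifted cohomologies. So there is a representation $R\neq0$ with $V\perp R$ for all $V\in\fM$.

By (Q1), $\fM$ maps to an affine subset of King's moduli space for $\theta=\chi(\cdot,R)$, so complete curves are contracted. By Lemma \ref{L:const}, the $\theta$-stable factors form a quiver collection whose extension closure contains $\fM$. Their classes are linearly independent and lie in the kernel of $\theta\neq0$. Hence this collection is shorter than $\fS$, and we conclude by induction.
\end{proof}

\subsection{Conclusions}

\begin{proposition}\label{P:blocks}
Let $v=v_1+\dots+v_\ell$ be an orthogonal decomposition at $H$ in which at least two summands have $\Delta\geq1/2$. Let $\fM_i$ be an $H$-component of class $v_i$. Then each $\fM_i$ has a minimal quiver collection $\fS_i$, and $(\fS_\ell,\dots,\fS_1)$ is an exceptional collection.
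\end{proposition}

\begin{proof}
If $\Delta(v_i)<1/2$, we take the bundle of Lemma \ref{L:basic}(b). Otherwise choose $j\neq i$ with $\Delta(v_j)\geq1/2$. By Lemma \ref{L:gen}(b) there is an $H$-stable and $\mu_0$-stable sheaf $U$ with class proportional to $v_j$. By Lemma \ref{L:basic}(a), \emph{every} $V\in\fM_i$ satisfies $V\perp U$ if $i<j$, and $V\perp U\otimes K$ if $i>j$. So $\fS_i$ exists by Theorem \ref{T:quiver} and Lemma \ref{L:minimal}.

Now let $i<j$, $S\in\fS_i$ and $S'\in\fS_j$. For all $V\in\fM_j$, the minimality of $\fS_i$ gives $S\perp V$, that is $V\perp S\otimes K$. The minimality of $\fS_j$ then gives $S'\perp S\otimes K$, that is $S\perp S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:refine}]
If two of the $V_i$ have $\Delta\geq1/2$, complete the collection of Proposition \ref{P:blocks} to a full one, and mutate the new objects into one of the blocks.

Otherwise there is an index $i$ such that $V_j=E_j^{\oplus n_j}$ for all $j\neq i$, and the $E_j$ form an exceptional collection in reverse order. Complete it, and mutate the new objects into position $i$. They then generate the category of all $G$ with $E_j\perp G$ for $j<i$ and $G\perp E_j$ for $j>i$. This category contains $V_i$.
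\end{proof}

\begin{definition}\label{D:obs}
A class $v$ of positive rank is \emph{obstructed} at $H$ if one of the following holds.
\begin{enumerate}
\item[(O1)] There is an $H$-stable exceptional bundle $E$ with $r(E)<r(v)$ and
\[
p_H(E)<p_H(v),\qquad\mu_H(v)-\mu_H(E)<\kappa_H,\qquad\chi(v,E)>0.
\]
\item[(O2)] There are a quiver collection $\fS$ and an $H$-component $\fM\subset\cK_\fS$, of class $w$ with $r(w)<r(v)$, such that
\[
p_H(w)>p_H(v),\qquad\mu_H(w)-\mu_H(v)<\kappa_H,\qquad\chi(S,v)=\chi(S,w)\quad(S\in\fS).
\]
\end{enumerate}
\end{definition}

In (O2) the class $w$ is determined by $v$ and $\fS$: it is the projection of $v$ to $K_0(\langle\fS\rangle)$. For $\fS=(E)$ we get $w=\chi(E,v)[E]$, and we recover the obstruction $\chi(E,v)>0$ of Dr\'ezet and Le Potier.

\begin{theorem}\label{T:obs}
\begin{enumerate}
\item[(a)] A class with an orthogonal decomposition of length at least $2$ at $H$ is obstructed at $H$.
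\item[(b)] A class which is obstructed at $H$ is not $H$-semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) If $\Delta(v_\ell)<1/2$, then (O1) holds. If $\Delta(v_1)<1/2$, then (O2) holds with a single bundle. Otherwise (O2) holds with $w=v_1$ and the collection $\fS_1$ of Proposition \ref{P:blocks}.

(b) Let $V$ be $H$-semistable of class $v$. Condition (O1) contradicts Lemma \ref{L:basic}(a), so assume (O2). By Lemma \ref{L:minimal} we may take $\fS$ minimal. The right adjoint of $\langle\fS\rangle\subset D^b(X)$ sends $V$ to an object $R=\bigoplus R_n[-n]$ of class $w$, where the $R_n$ are representations. For $W\in\fM$ we have
\[
\Hom(W,R_n)\oplus\Ext^1(W,R_{n-1})=\Ext^n(W,V),
\]
and this vanishes for $n\neq1$. By minimality, $R_n=0$ for $n\neq0,1$. Moreover
\[
[R_0]=w+[R_1],\qquad\Hom(W,R_0)=0,\qquad\Ext^1(W,R_1)=0
\]
for all $W\in\fM$. By (Q2), $R_0$ has a subrepresentation $A$ of class $w$.

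Since $\fM$ is open and dense among the representations of class $w$, there is a family $(A_c)$ over a curve with $A_{c_0}=A$ and general member in $\fM$. By \S\ref{S:ss}(2), after a base change there is a family $(W_c)$ in $\fM$ with $W_c\simeq A_c$ for general $c$. Semicontinuity gives $\Hom(W_{c_0},A)\neq0$. Hence $\Hom(W_{c_0},R_0)\neq0$, a contradiction.
\end{proof}

\section{Application to Hirzebruch surfaces}\label{S:hirz}

Let $E$ and $F$ be the minimal section and the fibre of $\FF_e$. Let $H=E+(m+e)F$ with $m>0$, so that $\kappa_H=2m+e+2$. A character is \emph{semiexceptional} if it is that of a direct sum of copies of one exceptional bundle.

Suppose that $v$ contains a torsion-free sheaf $V$ with $\Ext^2(V,V(-D))=0$, where $D=E+(\lceil m\rceil+e)F$. Let $v_1,\dots,v_\ell$ be the classes of the Gieseker HN factors of a general such sheaf. By \cite[Theorem 1.6]{CH21},
\begin{equation}\label{E:CH}
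\mu_H(v_1)-\mu_H(v_\ell)\leq1,\qquad\chi(v_i,v_j)=0\quad(i<j).
\end{equation}
The following is \cite[Conjecture 1.16]{CH21}.

\begin{corollary}\label{C:CH}
Suppose that more than one $v_i$ is not semiexceptional. Then $\ell=2$, and there is a full exceptional collection $(E_1,E_2,E_3,E_4)$ in $D^b(\FF_e)$ such that $v_1$ is a linear combination of $[E_3],[E_4]$ and $v_2$ is a linear combination of $[E_1],[E_2]$. For $e\leq1$ the $E_i$ can be taken to be vector bundles.
\end{corollary}

\begin{proof}
Lemmas \ref{L:basic} and \ref{L:min} hold on $\FF_e$ with the same proofs. (A rigid torsion-free sheaf is locally free, because the connected automorphism group of $\FF_e$ has no fixed points.) Apply Lemma \ref{L:min} to each $v_i$, with $J$ defined by fixing the first two coordinates of $p_H$. This writes $v_i$ as an orthogonal sum of $H$-semistable pieces. For $i<j$, the Euler pairings of the pieces of $v_i$ with those of $v_j$ are nonpositive, and their sum is zero by \eqref{E:CH}. So all the pieces together form an orthogonal decomposition of $v$. If $v_i$ is not semiexceptional, then it has either several pieces, or a single piece with $\Delta\geq1/2$.

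Deform the projective bundle $\FF_e\to\PP^1$ to a surface $X\in\{\FF_0,\FF_1\}$. This identifies the Picard and Grothendieck groups, and $H$ stays ample. The $H$-semistable sheaves deform because $\Ext^2$ vanishes, and they stay semistable. So we get an orthogonal decomposition on $X$, and Theorem \ref{T:refine} applies. A block of length one only contains classes with $\chi(u,u)>0$, apart from zero. Hence each $v_i$ which is not semiexceptional occupies at least two of the four objects. This gives $\ell=2$ and the required collection on $X$.

This collection is obtained by mutations and shifts from $(\cO,\cO(F),\cO(\xi),\cO(\xi+F))$, where $\xi$ is the relative hyperplane class. The latter is a full exceptional collection on every fibre of the deformation. The effect of a mutation on classes depends only on $\chi$. So the same operations on $\FF_e$ produce a full exceptional collection with the same classes.

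Finally let $e\leq1$, and shift the $E_i$ to make them sheaves. If one member $T$ of a block is a line bundle on a $(-1)$-curve, then the other member $B$ is a vector bundle, as the block has a class of positive rank. By \eqref{E:skew} their Euler pairing is $\pm r(B)\neq0$. So the mutation of $T$ through $B$ has nonzero rank, and is a shifted bundle.
\end{proof}

\begin{example}
On $\FF_0$ let $v$ have $(r,\nu,\Delta)=(15,E/5+F/3,3/5)$, one of the examples of \cite{CH21}. The quiver collection $\fS=(\cO(F),\cO(E-2F))$ has four arrows. The projection of $v$ is $w=[\cO(F)]+[\cO(E-2F)]$. For $25/9<m<3$, the nonsplit extensions of $\cO(F)$ by $\cO(E-2F)$ are slope-stable. They are parametrized by $\PP^3$ and form an $H$-component. In this range $0<\mu_H(w)-\mu_H(v)<\kappa_H$, so (O2) holds.
\end{example}

\section{Application to del Pezzo surfaces}\label{S:dP}

To apply the previous results we need narrow classes to start from. As in \cite{CH21,LeZ24}, we build them from line bundles. In low degree we do this only for a multiple of the given class, and Theorem \ref{T:refine} then allows us to divide.

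When $X\neq\PP^1\times\PP^1$ we write it as a blow-up of $\PP^2$, with line class $L$ and exceptional curves $E_1,\dots,E_{9-d}$. A direct sum of line bundles $M_1,\dots,M_r$ has
\begin{equation}\label{E:var}
\Delta=-\frac1{2r}\sum_j(M_j-\nu)^2.
\end{equation}
Tensoring a summand with an ideal sheaf of points, we realize every class with the same rank, the same $c_1$ and larger discriminant.

\subsection{Sums of line bundles}

\begin{lemma}\label{L:high}
If $d\geq5$, every class $v$ with positive rank and $\Delta(v)\geq1/2$ is narrow at $-K$.
\end{lemma}

\begin{proof}
Write $\nu(v)=aL-\sum b_iE_i$. Choose $M_j=a_jL-\sum b_{ij}E_i$, for $1\leq j\leq r(v)$, by rounding each coefficient up or down so that $\sum M_j=c_1(v)$. Distribute the upward roundings of $b_1,b_2,\dots$ consecutively in cyclic order of $j$. Then $\sum_ib_{ij}$ varies by at most $1$, and the degrees of the $M_j$ differ by at most $4<d$. By \eqref{E:var}, their sum has $\Delta\leq(9-d)/8\leq1/2$. On $\PP^1\times\PP^1$, rounding the bidegrees gives degrees differing by at most $4$, and $\Delta\leq1/4$.
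\end{proof}

For $d=4,3,2,1$, the lattice $\Lambda:=K^\perp\subset\Pic X$ is the root lattice $D_5,E_6,E_7,E_8$ respectively. The map $x$ identifies the line bundles of degree $k$ with a coset $\Lambda_k$ of $\Lambda$ in the dual lattice $\Lambda^*$. Every coset occurs exactly once as $k$ runs modulo $d$.

Let $g_k(u)$ be the squared distance from a point $u$ to $\Lambda_k$. We use the following facts \cite[Chapter 21]{CS99}. Translations by $\Lambda^*$ preserve the alcoves of the affine Weyl group. On each alcove, $g_k$ is the squared distance to its unique vertex in $\Lambda_k$. The nonzero vertices of the fundamental alcove are the fundamental weights divided by their marks, and those outside $\Lambda^*$ have the following squared norms:
\[
D_5:\ \tfrac12,\tfrac34;\qquad
E_6:\ \tfrac12,\tfrac23,\tfrac56;\qquad
E_7:\ \tfrac12,\tfrac23,\tfrac34,\tfrac56,\tfrac78,1;\qquad
E_8:\ \tfrac12,\tfrac23,\tfrac34,\tfrac45,\tfrac56,\tfrac78,\tfrac89,1.
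\]
So $g_k(u)\leq1$ for all $k$ whenever $u\notin\Lambda^*$ is a vertex of an alcove. For $E_8$, moreover, $g_0(u)\geq1$ holds only at the points $u=(a+a')/2$ with $a,a'\in\Lambda$ and $|a-a'|^2=4$.

\begin{lemma}\label{L:low}
Let $d\leq4$, and let $v$ have positive rank, $\Delta(v)\geq1/2$ and $0\leq\mu_0(v)<1$. If $v$ satisfies \eqref{E:DL}, then a positive multiple of $v$ contains a direct sum of torsion-free sheaves of rank one and degree $0$ or $1$.
\end{lemma}

\begin{proof}
Put $t:=\mu_0(v)$ and $y:=x(\nu(v))$, and consider
\[
\varphi(u):=(1-t)g_0(u)+t\,g_1(u)-|u-y|^2.
\]
Since $g_k(u)-|u|^2=\min_{a\in\Lambda_k}(|a|^2-2\langle a,u\rangle)$, the function $\varphi$ is concave. It is affine on each alcove and tends to $-\infty$ at infinity, so it attains its maximum at a vertex $u$.

Let $C_k$ be the convex hull of the points of $\Lambda_k$ nearest to $u$. At the maximum, $0$ is a supergradient of $\varphi$, which means that $y\in(1-t)C_0+tC_1$. So $\nu(v)$ is a rational convex combination of line bundles $M$ of degrees $k=0,1$ with $|x(M)-u|^2=g_k(u)$, where those of degree $1$ have total weight $t$. Clearing denominators, we get a direct sum $V$ of such line bundles whose rank is divisible by $r(v)$. By \eqref{E:var} and \eqref{E:P},
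\[
\nu(V)=\nu(v),\qquad2\Delta(V)=\varphi(u)-\frac{t(1-t)}d.
\]
It remains to show that $\Delta(V)\leq\Delta(v)$. If $u\notin\Lambda^*$, this is clear, since $\varphi(u)\leq1$.

Otherwise $u=x(M)$ for a line bundle $M$ of degree $j$ with $1\leq j\leq d$. Put $s:=j-t$, so that $0<s\leq d$. If $s<d$, then $\chi(M,v)\leq0$ by \eqref{E:DL}. If $s=d$, then $M\otimes K$ has the same slope as $v$, and
\[
\chi(M,v)=\chi(v,M\otimes K)=\chi(M\otimes K,v)\leq0
\]
by \eqref{E:skew} and \eqref{E:DL}. In both cases, \eqref{E:RR} and \eqref{E:P} give
\[
2\Delta(v)\geq2-s+\frac{s^2}d-|u-y|^2.
\]

For $i=1,2,3,4$, the classes $E_1$, $L-E_1$, $L$ and $2L-E_1-E_2$ have degree $i$ and square $i-2$. So $\Lambda_i$ contains a vector of squared norm at most $h(i):=2-i+i^2/d$, and this is also true for $i=0$. As $u-\Lambda_k=\Lambda_{j-k}$, we get $g_0(u)\leq h(j)$ and $g_1(u)\leq h(j-1)$. Therefore
\[
2\Delta(V)\leq(1-t)h(j)+t\,h(j-1)-\frac{t(1-t)}d-|u-y|^2=2-s+\frac{s^2}d-|u-y|^2\leq2\Delta(v).\qedhere
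\]
\end{proof}

\subsection{Saturation}

\begin{lemma}\label{L:nef}
Let $d\leq4$, and let $v$ be a class of positive rank which is proportional to the class of a $\mu_0$-stable sheaf. Then there is a nef class $F\neq0$ such that $v$ is narrow at all polarizations close to $F$.
\end{lemma}

\begin{proof}
It is enough to find in $v$ a direct sum of torsion-free sheaves of rank one whose $F$-degrees differ by less than $-K\cdot F$.

Suppose that $\nu(v)\cdot F\notin\ZZ$ for some conic class $F$, so that $-K\cdot F=2$. Take a sum of line bundles with the rank and $c_1$ of $v$, whose $F$-degrees take two consecutive values. Twist one summand of higher degree by $nF$, and one of lower degree by $-nF$. This increases $\ch_2$ by $n$, so for large $n$ the discriminant is at most $\Delta(v)$.

Now suppose that $\nu(v)\cdot F\in\ZZ$ for all conic classes $F$. Every root is a difference of two conic classes, so these span the lattice of classes of even degree. Hence, up to a twist by a line bundle, $\nu(v)$ is $0$ or $K/2$. We take $F=L$, for which $-K\cdot F=3$. In the first case we start from $\cO^{\oplus r(v)}$. In the second case $r(v)$ is even, and $\chi(\cO,v)\leq0$ by stability. We start from $(\cO(-L)\oplus\cO(K+L))^{\oplus r(v)/2}$, which has $\chi=0$ and $L$-degrees $-1$ and $-2$.
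\end{proof}

\begin{proposition}\label{P:sat}
If a positive multiple of $v\in K_0(X)$ is $H$-semistable, then so is $v$.
\end{proposition}

\begin{proof}
We use induction on $r(v)$, for all $H$ at once. If $\Delta(v)<1/2$, the claim follows from Lemma \ref{L:basic}(b), because exceptional classes are primitive. So let $\Delta(v)\geq1/2$. By Lemma \ref{L:gen}(b) there is an $H$-stable and $\mu_0$-stable sheaf $W$ of class $w=\lambda v$, with $\lambda\in\QQ_{>0}$.

Orthogonal decompositions can be multiplied by positive integers. So by Theorem \ref{T:obs}, $v$ has no orthogonal decomposition of length at least $2$ at a polarization for which $w$ is semistable.

It is therefore enough to find a polarization $H'$ at which $v$ is narrow, and such that $w$ is semistable along the whole segment from $-K$ to $H'$. Indeed, $v$ is then $H'$-semistable. Two applications of Lemma \ref{L:cross} show that it is $(-K)$-semistable, and then $H$-semistable.

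For $d\geq5$ we take $H'=-K$, by Lemma \ref{L:high}. For $d\leq4$, take $F$ as in Lemma \ref{L:nef} and put $H_t:=-(1-t)K+tF$. Choose a rational $t_1<1$ such that $v$ is narrow at $H_{t_1}$. If $w$ is $H_t$-semistable for all $t\leq t_1$, we are done. Otherwise let $t_0$ be the infimum of the $t$ for which it is not. We have $t_0>0$ because $W$ is $\mu_0$-stable, and $w$ contains a $\mu_{H_{t_0}}$-semistable sheaf.

There are thus rational numbers $t\geq t_0$, arbitrarily close to $t_0$, such that $w$ has an orthogonal decomposition $w=w_1+\dots+w_\ell$ at $H_t$ with $\ell\geq2$. By Lemma \ref{L:min} we may assume that the slopes differ by at most $\kappa_{H_t}/2$. By Theorem \ref{T:refine}, the $w_i$ are the components of $w$ in a direct sum decomposition of the lattice $K_0(X)$. Hence the classes $v_i:=w_i/\lambda$ are integral. They have smaller rank than $v$, so by induction they contain $H_t$-semistable sheaves $V_i$.

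Only finitely many classes $v_i$ can arise in this way, by \S\ref{S:ss}(3). So we can take $t$ so close to $t_0$ that none of them has a wall in $(t_0,t]$, and that their $H_{t_0}$-slopes differ by less than $\kappa_{H_{t_0}}$. Then $\bigoplus V_i$ is narrow at $H_{t_0}$. We take $H'=H_s$ with $s$ slightly smaller than $t_0$.
\end{proof}

\subsection{The anticanonical polarization}

\begin{proof}[Proof of Theorem \ref{T:anti}]
Condition \eqref{E:DL} is necessary by Lemmas \ref{L:gen}(b) and \ref{L:ineq}. The last sentence of the theorem follows from Lemma \ref{L:gen}.

Now assume \eqref{E:DL}. By Lemmas \ref{L:high} and \ref{L:low}, a positive multiple $Nv$ is a sum of $(-K)$-semistable classes with slopes in a closed interval $I$. Here either $I$ has length less than $d$, or $d=1$ and $I=[k,k+1]$ with $k\in\ZZ$. (To apply Lemma \ref{L:low} we twist by a line bundle, which does not affect \eqref{E:DL}.) Let $Nv=v_1+\dots+v_\ell$ be the decomposition given by Lemma \ref{L:min}. By Proposition \ref{P:sat}, it suffices to show that $\ell=1$. So suppose that $\ell\geq2$. Since $\mu_0(v)$ is a weighted average of the $\mu_0(v_i)$, we have
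\[
0\leq\mu_0(v_1)-\mu_0(v)<d,\qquad0\leq\mu_0(v)-\mu_0(v_\ell)<d.
\]

If $v_1=n[E]$ with $E$ exceptional, then $\chi(E,Nv)\geq n>0$, against \eqref{E:DL}. If $v_\ell=n[E]$, then similarly $\chi(v,E)>0$. When $E$ and $v$ have the same slope, this says that $\chi(E,v)>0$. Otherwise $E\otimes K^{-1}$ lies in the range of \eqref{E:DL}, and $\chi(E\otimes K^{-1},v)>0$. Both are excluded.

So $\Delta(v_1),\Delta(v_\ell)\geq1/2$. The divisor $D:=\nu(v_\ell)-\nu(v_1)$ has degree $-s$ with $0\leq s\leq d$, and $\chi(v_1,v_\ell)\geq0$ gives $P(D)\geq\Delta(v_1)+\Delta(v_\ell)\geq1$. By \eqref{E:P} we must have
\[
\Delta(v_1)=\Delta(v_\ell)=\tfrac12,\qquad x(D)=0,\qquad s\in\{0,d\}.
\]
If $s=0$, then $v_1$ and $v_\ell$ are proportional, which is impossible. Hence $s=d=1$, $D=K$ and $\mu_0(v_\ell)=k$.

Put $c:=x(\nu(v_\ell))$. The class $v_\ell$ is semistable, so it satisfies \eqref{E:DL}. Applied to the line bundles of degree $k$, this gives $g_0(c)\geq1$. Hence there are line bundles $M,M'$ of degree $k$ with $\nu(v_\ell)=(M+M')/2$ and $(M-M')^2=-4$. The class $u:=[M]+[M']$ has $\Delta=1/2$, and it is primitive because $c\notin\Lambda$. Thus $v_\ell$ and $v_1$ are positive integer multiples of $u$ and $u\otimes K^{-1}$ respectively.

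By \eqref{E:P} we have $\chi(M\otimes K^{-1},M')=-1$, so there is a nonsplit extension
\[
0\to M'\to G\to M\otimes K^{-1}\to0.
\]
A line subbundle of $G$ of degree at least $k+1$ would split it. So $G$ is $\mu_0$-stable, of slope $k+1/2$. Now $v_1+v_\ell$ is the sum of $[G]$ and of classes of line bundles of degrees $k$ and $k+1$. Substituting this in the decomposition lowers $\sum r(v_i)\mu_0(v_i)^2$ by $1/2$, contradicting minimality.
\end{proof}

\subsection{Arbitrary polarizations}

\begin{proof}[Proof of Theorem \ref{T:any}]
Let $v$ be $H$-semistable. By Lemma \ref{L:gen}(b), a positive multiple of $v$ is semistable along the whole segment from $-K$ to $H$. By Proposition \ref{P:sat}, so is $v$. By Theorem \ref{T:obs}(b), it is nowhere obstructed on the segment.

Conversely, suppose that $v$ is $(-K)$-semistable but not $H$-semistable. By Lemma \ref{L:cross}, it has an orthogonal decomposition of length at least $2$ at some point of the segment. It is obstructed there by Theorem \ref{T:obs}(a).
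\end{proof}

\begin{thebibliography}{AHH23}

\bibitem[AHH23]{AHH23} J. Alper, D. Halpern-Leistner, and J. Heinloth. Existence of moduli spaces for algebraic stacks. \emph{Invent. Math.}, 234, 2023.

\bibitem[AHR20]{AHR20} J. Alper, J. Hall, and D. Rydh. A Luna \'etale slice theorem for algebraic stacks. \emph{Ann. of Math.}, 191, 2020.

\bibitem[BM14]{BM14} A. Bayer and E. Macr\`i. Projectivity and birational geometry of Bridgeland moduli spaces. \emph{J. Amer. Math. Soc.}, 27, 2014.

\bibitem[CH21]{CH21} I. Coskun and J. Huizenga. Existence of semistable sheaves on Hirzebruch surfaces. \emph{Adv. Math.}, 381, 2021. arXiv:1907.06739.

\bibitem[CS99]{CS99} J. H. Conway and N. J. A. Sloane. \emph{Sphere packings, lattices and groups}. Springer, third edition, 1999.

\bibitem[Del25]{Del25} H. Dell. Stability conditions on free abelian quotients. \emph{\'Epijournal G\'eom. Alg\'ebrique}, 9, Article 16, 2025.

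\bibitem[DLP85]{DLP85} J.-M. Dr\'ezet and J. Le Potier. Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 18, 1985.

\bibitem[Dr\'e87]{Dre87} J.-M. Dr\'ezet. Fibr\'es exceptionnels et vari\'et\'es de modules de faisceaux semi-stables sur $\PP_2(\mathbb C)$. \emph{J. Reine Angew. Math.}, 380, 1987.

\bibitem[DW11]{DW11} H. Derksen and J. Weyman. The combinatorics of quiver representations. \emph{Ann. Inst. Fourier}, 61, 2011.

\bibitem[FLZ22]{FLZ22} L. Fu, C. Li, and X. Zhao. Stability manifolds of varieties with finite Albanese morphisms. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn. \emph{The geometry of moduli spaces of sheaves}. Cambridge University Press, second edition, 2010.

\bibitem[Kar94]{Kar94} B. V. Karpov. Semistable sheaves on Del Pezzo surfaces and Kronecker modules. arXiv:alg-geom/9409007, 1994.

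\bibitem[Kin94]{Kin94} A. D. King. Moduli of representations of finite dimensional algebras. \emph{Q. J. Math.}, 45, 1994.

\bibitem[KO95]{KO95} S. A. Kuleshov and D. O. Orlov. Exceptional sheaves on del Pezzo surfaces. \emph{Russian Acad. Sci. Izv. Math.}, 44, 1995.

\bibitem[LeZ24]{LeZ24} D. Levine and S. Zhang. Brill--Noether and existence of semistable sheaves for del Pezzo surfaces. \emph{Ann. Inst. Fourier}, 2024. arXiv:1910.14060.

\bibitem[LiZ19]{LiZ19} C. Li and X. Zhao. Smoothness and Poisson structures of Bridgeland moduli spaces on Poisson surfaces. \emph{Math. Z.}, 291, 2019.

\bibitem[Mai17]{Mai17} A. Maiorana. Moduli of semistable sheaves as quiver moduli. arXiv:1709.05555, 2017.

\bibitem[MW97]{MW97} K. Matsuki and R. Wentworth. Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface. \emph{Internat. J. Math.}, 8, 1997.

\bibitem[PT19]{PT19} D. Piyaratne and Y. Toda. Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants. \emph{J. Reine Angew. Math.}, 747, 2019.

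\bibitem[Rud94]{Rud94} A. N. Rudakov. A description of Chern classes of semistable sheaves on a quadric surface. \emph{J. Reine Angew. Math.}, 453, 1994.

\bibitem[Rud96]{Rud96} A. N. Rudakov. Versal families and the existence of stable sheaves on a Del Pezzo surface. \emph{J. Math. Sci. Univ. Tokyo}, 3, 1996.

\bibitem[Sch91]{Sch91} A. Schofield. Semi-invariants of quivers. \emph{J. London Math. Soc.}, 43, 1991.

\bibitem[Sch92]{Sch92} A. Schofield. General representations of quivers. \emph{Proc. London Math. Soc.}, 65, 1992.

\bibitem[Tod08]{Tod08} Y. Toda. Moduli stacks and invariants of semistable objects on K3 surfaces. \emph{Adv. Math.}, 217, 2008.

\end{thebibliography}

\end{document}
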